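# Baumgartner's axiom is consistent with $\mathfrak p=\aleph_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baumgartner's axiom BA says that all $\aleph_1$-dense sets of reals are order isomorphic. We construct a model of BA in which $\mathfrak p=\aleph_1$, answering a 1989 question of Todorčević. We also prove the 1987 conjecture of Steprāns and Watson that BA implies its analogue for every $\mathbb R^n$. Finally, we answer a question of Kunen by constructing in ZFC two $\aleph_1$-dense sets with no differentiable injection from the first into the second.

## 1. Introduction

A subset of a space $Z$ is *$\aleph_1$-dense* if it meets every nonempty open set in exactly $\aleph_1$ points. The statement $\mathrm{BA}(Z)$ says that for any two such sets $A,B$, some autohomeomorphism of $Z$ maps $A$ onto $B$. The axiom BA is equivalent to $\mathrm{BA}(\mathbb R)$.

A *pseudointersection* of a family of subsets of $\omega$ is an infinite set almost contained in every member. The cardinal $\mathfrak p$ is the least size of a family whose finite intersections are infinite but which has no pseudointersection. The cardinal $\mathfrak b\geq\mathfrak p$ is the least size of a subset of $\omega^\omega$ contained in no $\sigma$-compact set.

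### Previous results

Baumgartner [3] proved that BA is consistent. Avraham and Shelah [1] showed that it does not follow from $\mathrm{MA}+\neg\mathrm{CH}$. In contrast, $\mathfrak p>\aleph_1$ already implies $\mathrm{BA}(\mathbb R^n)$ for $n\geq2$ (Steprāns and Watson [12]), as well as $\mathrm{BA}(2^\omega)$ and $\mathrm{BA}(\omega^\omega)$ (Baldwin and Beaudoin [2]).

Todorčević [15] proved that BA implies $\mathfrak b>\aleph_1$ and asked whether it implies $\mathfrak p>\aleph_1$. Steprāns and Watson [12] conjectured that BA implies $\mathrm{BA}(\mathbb R^n)$, which would follow from a positive answer. Both problems are recorded as open in Switzer's 2025 papers [13, 14]. In [14] he shows that for every $\subseteq^*$-decreasing $\omega_1$-sequence of infinite sets there are $A,B$ such that each of the known forcings for making $A$ and $B$ isomorphic adds a pseudointersection. Thus $\mathfrak p>\aleph_1$ in all previously known models of BA.

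Kunen [9] studied how smooth the isomorphisms can be. Under PFA he found, for any $\aleph_1$-dense $D,E\subseteq\mathbb R$, an increasing, differentiable, Lipschitz map taking an $\aleph_1$-dense $D^*\subseteq D$ onto $E$. He asked whether one can have $D^*=D$. He later obtained absolutely continuous isomorphisms from $D$ onto $E$ [10].

### New results

**Theorem A.** Assume GCH. There is a ccc forcing extension in which BA holds and
$$\mathfrak p=\aleph_1<\mathfrak b=2^{\aleph_0}=\aleph_2 .$$

So the Steprāns–Watson conjecture cannot be proved by way of $\mathfrak p$. It is nevertheless true. Following Medini and Switzer [13], let $\mathrm{BA}^-$ say that any two $\aleph_1$-dense subsets of $\omega^\omega$ are homeomorphic. Manifolds are nonempty, separable, metrizable and without boundary.

**Theorem B.** Let $Z$ be $2^\omega$, $\omega^\omega$, or a manifold of dimension at least $2$. Then $\mathrm{BA}(Z)$ is equivalent to $\mathrm{BA}^-$, and follows from BA.

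By Theorem A, none of these statements implies $\mathfrak p>\aleph_1$.

**Theorem C.** There are $\aleph_1$-dense $D,E\subseteq\mathbb R$ such that for every injection $f:D\to E$, uncountably many $d\in D$ satisfy
$$\limsup_{x\to d}\frac{|f(x)-f(d)|}{|x-d|^\theta}=\infty\qquad\text{for all }\theta>0 .$$

### Method

To prove Theorem A we add a tower by Hechler's forcing [5] and preserve it while adding isomorphisms. There are two new ingredients.

First, our finite approximations to an isomorphism $A\to B$ may contain auxiliary pairs $(x,y)$ with $x\notin A$ and $y\notin B$. This takes us outside the scope of [14]. There are so many auxiliary pairs that the closed set of tuples obstructing a dense set of conditions is always scattered in a suitable sense. It therefore carries a rank.

Second, we work with two uncountable families of conditions. They are compatible with each other, but they describe almost disjoint members of the tower. Using the rank, we show that either family can be extended into dense sets without losing these properties.

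The use of almost disjoint copies of a generic real is inspired by Judah and Shelah's preservation argument for Suslin ccc forcing [6]. The ccc argument in Section 2 extends Baumgartner's, in the form given in [9, Lemma 5.3].

## 2. Adding one isomorphism

For points of the plane, write $(x,y)\sim(x',y')$ if $(x-x')(y-y')>0$, and call such points *related*. A *chain* is a set of pairwise related points, that is, the graph of a strictly increasing partial function. For $z,z'\in(\mathbb R^2)^k$, write $z\sim z'$ if $z_i\sim z'_i$ for all $i<k$. This relation is symmetric and open. For sets, $U\sim V$ means that every element of $U$ is related to every element of $V$.

A *box* in $(\mathbb R^2)^k$ is a product of $2k$ nonempty bounded open intervals with rational endpoints. Its *factors* are the planar boxes $W_i$ with $W=W_0\times\dots\times W_{k-1}$. We write $W\Subset O$ if $\overline W\subseteq O$.

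### Thin sets

Let $k\geq1$. A nonempty $P\subseteq(\mathbb R^2)^k$ is *thick* if every nonempty relatively open subset of $P$ contains two related elements. Closures and nonempty relatively open subsets of thick sets are thick. A set is *thin* if it has no thick subset.

Let $K$ be a thin, relatively closed subset of a box $O$. Put $K^{(0)}=K$ and take intersections at limits. Let $K^{(\gamma+1)}$ consist of those points of $K^{(\gamma)}$ all of whose neighbourhoods contain two related elements of $K^{(\gamma)}$. These sets are relatively closed in $O$. They are eventually empty, since a nonempty fixed point of this operation is thick. For a box $W\Subset O$ put
$$\rho(K,W)=\min\{\gamma:\overline W\cap K^{(\gamma)}=\emptyset\}.$$

**Lemma 2.1.** If $\rho(K,W)>0$, there is a rational $\delta>0$ with the following property. If $W^0,W^1\subseteq W$ are boxes with $\overline{W^0}\sim\overline{W^1}$ and $\operatorname{diam}(W^0\cup W^1)<\delta$, then $\rho(K,W^i)<\rho(K,W)$ for some $i<2$.

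*Proof.* By compactness, $\rho(K,W)$ is a successor $\eta+1$. Every point of the compact set $L=\overline W\cap K^{(\eta)}$ has a neighbourhood containing no two related elements of $L$. Let $\delta$ be a Lebesgue number for this cover. Then $\overline{W^0}$ and $\overline{W^1}$ cannot both meet $L$. ∎

### Admissible sets

Call $X\subseteq\mathbb R^2$ *admissible* if $|X|=\aleph_1$ and the following hold for every $k\geq1$.

**(A1)** Among uncountably many pairwise disjoint $k$-tuples of points of $X$, some two are related.

**(A2)** If $P\subseteq(\mathbb R^2)^k$ is thick and $O\supseteq P$ is open, then some $z\in X^k\cap O$ lies in the closure of $\{y\in P:y\sim z\}$.

Let $\mathbb Q(X)$ be the set of finite chains in $X$, ordered by reverse inclusion.

This forcing is ccc. Given uncountably many conditions, pass to a $\Delta$-system whose non-root parts have a fixed size $k$. We may assume that the $i$-th non-root point always lies in a fixed box $U_i$, where $U_i\sim U_j$ for $i\neq j$. By (A1), two of the non-root parts are related, and the union of the corresponding conditions is a chain.

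Boxes are thick, so (A2) makes $X$ dense in the plane. In particular, $\mathbb Q(X)$ has incompatible conditions.

**Proposition 2.2.** Assume CH. Let $A,B\subseteq\mathbb R$ be both $\aleph_1$-dense or both empty. Suppose:

(†) For every closed thick $P$, the set of $z\in P$ with no real coordinate in $A\cup B$ is nonmeagre in $P$.

Then there is an admissible $X$ such that $\mathbb Q(X)$ forces $A$ and $B$ to be order isomorphic.

*Proof.* There are three kinds of *task*:

1. pairs $(a,I)$ with $a\in A$ and $I$ a rational interval;
2. pairs $(I,b)$ with $b\in B$ and $I$ a rational interval;
3. closed thick sets $P\subseteq(\mathbb R^2)^k$, for $k\geq1$.

List the tasks without repetition as $\tau_\xi$ $(\xi<\omega_1)$. List all closed subsets of the spaces $(\mathbb R^2)^k$ as $C_\xi$ $(\xi<\omega_1)$.

We recursively choose finite tuples $w_\xi$ of points of the plane, called *blocks*. At step $\xi$, take a countable $M_\xi\prec H(\aleph_2)$ containing $\tau_\xi$ and all $C_\eta,w_\eta$ with $\eta<\xi$.

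- If $\tau_\xi=(a,I)$, let $w_\xi=(a,b)$ with $b\in (B\cap I)\setminus M_\xi$.
- If $\tau_\xi=(I,b)$, let $w_\xi=(a,b)$ with $a\in (A\cap I)\setminus M_\xi$.
- If $\tau_\xi=P$, use (†) to choose $w_\xi\in P$ with no coordinate in $A\cup B$, lying in every dense relatively open subset of $P$ that belongs to $M_\xi$.

Let $X$ be the set of points occurring in blocks. It has size $\aleph_1$, since it meets every line of slope $1$.

*The isomorphism.* If $a\in A$ is not in the domain of a finite chain $c$, then $\{a\}\times I\sim c$ for some rational interval $I$. So we can add the block for $(a,I)$ to $c$. Hence the generic chain has $A$ inside its domain, and likewise $B$ inside its range. Every point of $X$ lies either in $A\times B$ or in $(\mathbb R\setminus A)\times(\mathbb R\setminus B)$. Therefore the generic chain maps $A$ onto $B$.

*Proof of (A2).* Choose a box $W\Subset O$ meeting $P$. Then $P^*=\overline{P\cap W}$ is a task $\tau_\xi$. For each $j\geq1$, the set
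$$\{z\in P^*:\exists y\in P\ (y\sim z\text{ and }|y-z|<1/j)\}$$
contains the set defined in the same way with $P^*$ in place of $P$, because $\sim$ is open. The latter set is dense and open in $P^*$ and belongs to $M_\xi$. So $z=w_\xi$ works.

*Proof of (A1).* Assign to each point of $X$ a block containing it. Given uncountably many pairwise disjoint tuples, each block is used by only finitely many of them. After thinning out, different tuples use disjoint sets of blocks, and all are extracted from their blocks in the same way. So it suffices to prove the following.

> Let $\mathcal F$ be an uncountable family of pairwise disjoint $n$-element subsets of $\omega_1$. For $s\in\mathcal F$ let $u_s$ be the concatenation of the $w_\xi$, $\xi\in s$, in increasing order. Suppose that the length and kind of the $j$-th block do not depend on $s$. Then $u_s\sim u_{s'}$ for some distinct $s,s'$.

We induct on $n$, the case $n=0$ being trivial. For $n>0$, write $u_s=(v_s,w_{\xi(s)})$, where $\xi(s)=\max s$. Let $C$ be the closure of $\{u_s:s\in\mathcal F\}$. As $\sim$ is open and irreflexive, it suffices to find two related elements of $C$. Discarding countably many $s$, we have $C,v_s\in M_{\xi(s)}$.

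Suppose that the last task is a thick set $P_s$. The closed set $\{y\in P_s:(v_s,y)\in C\}$ belongs to $M_{\xi(s)}$ and contains $w_{\xi(s)}$. So it has nonempty interior in $P_s$, and hence contains related elements $y^0_s,y^1_s$. After thinning out, these lie in fixed boxes $W^0\sim W^1$. By induction there are distinct $s,s'$ with $v_s\sim v_{s'}$. Then $(v_s,y^0_s)\sim(v_{s'},y^1_{s'})$.

Suppose that the last task is $(a_s,I_s)$, with block $(a_s,b_s)$. Each $a$ occurs in only countably many tasks, so we may assume that the $a_s$ are distinct. The set $\{y\in\mathbb R:(v_s,a_s,y)\in C\}$ belongs to $M_{\xi(s)}$ and contains $b_s\notin M_{\xi(s)}$. So it is not a singleton. After thinning out, it has elements $y_s^-<r<y_s^+$, where $r$ is a fixed rational. By induction there are distinct $s,s'$ with $v_s\sim v_{s'}$, say with $a_s<a_{s'}$. Then $(v_s,a_s,y_s^-)\sim(v_{s'},a_{s'},y^+_{s'})$.

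The remaining kind of task is symmetric. ∎

## 3. The iteration

Assume GCH. We define posets $\mathbb P_\xi$ for $1\leq\xi\leq\omega_2$. For $1\leq\xi<\omega_2$ we also choose $\mathbb P_\xi$-names $\dot x^\xi_\nu$ $(\nu<\omega_1)$ for an injective enumeration of an admissible set $\dot X_\xi$.

A condition $p\in\mathbb P_\xi$ consists of:

- a *height* $n^p\in\omega$, a finite set $F^p\subseteq\omega_1$, and *rows* $t^p_\alpha\subseteq n^p$ for $\alpha\in F^p$;
- a finite partial function $U^p$ from $[1,\xi)\times\omega_1$ to planar boxes.

We call $U^p(\zeta,\nu)$ the box of $p$ at *stage* $\zeta$ with *index* $\nu$. The *support* of $p$ is the set of stages at which it has a box. The restriction $p{\restriction}\zeta$ deletes all boxes at stages $\geq\zeta$. Whenever the boxes are defined, we require that $p{\restriction}\zeta\in\mathbb P_\zeta$ and
$$p{\restriction}\zeta\Vdash\dot x^\zeta_\nu\in U^p(\zeta,\nu),\qquad U^p(\zeta,\nu)\sim U^p(\zeta,\nu')\quad(\nu\neq\nu').$$

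Put $q\leq p$ if:

1. $n^q\geq n^p$, $F^q\supseteq F^p$, and $t^q_\alpha\cap n^p=t^p_\alpha$ for $\alpha\in F^p$;
2. $t^q_\beta\setminus n^p\subseteq t^q_\alpha$ whenever $\alpha<\beta$ are in $F^p$;
3. $\operatorname{dom}U^q\supseteq\operatorname{dom}U^p$, and $U^q(\zeta,\nu)\subseteq U^p(\zeta,\nu)$ on $\operatorname{dom}U^p$.

If $r\leq p{\restriction}\zeta$ in $\mathbb P_\zeta$, let $r^\frown p$ be $r$ together with the boxes of $p$ at stages $\geq\zeta$. This is a condition below $p$.

The poset $\mathbb P_1$ is Hechler's ccc tower forcing. It adds infinite sets $T_\alpha=\bigcup_{p\in G}t^p_\alpha$ with $T_\beta\subseteq^*T_\alpha$ for $\alpha<\beta<\omega_1$.

For $p\in\mathbb P_{\xi+1}$, let $\dot c(p)$ name the chain $\{\dot x^\xi_\nu:(\xi,\nu)\in\operatorname{dom}U^p\}$. The points of a finite chain can be enclosed in arbitrarily small, pairwise related boxes. It follows that $p\mapsto(p{\restriction}\xi,\dot c(p))$ is a dense embedding into $\mathbb P_\xi*\mathbb Q(\dot X_\xi)$. At limits we take unions. So this is a presentation of a finite support ccc iteration. For $\xi<\omega_2$ we have $|\mathbb P_\xi|=\aleph_1$, and CH holds in $V[G_\xi]$.

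It remains to choose the $X_\xi$. By the usual bookkeeping, assign each pair $A,B$ of $\aleph_1$-dense sets in the final model to a stage $\xi$ of cofinality $\omega_1$ such that $A,B\in V[G_\eta]$ for some $\eta<\xi$. At that stage apply Proposition 2.2 to $A,B$. At all other stages apply it with $A=B=\emptyset$.

We check (†) in $V[G_\xi]$. Suppose that we are given a closed thick $P$ and countably many closed nowhere dense subsets of it. Increasing $\eta<\xi$, we may assume that they are coded in $V[G_\eta]$. The next $\omega$ stages add a Cohen real. So in $V[G_\xi]$ some point of $P$ avoids every closed nowhere dense subset of $P$ coded in $V[G_\eta]$. Since $P$ is thick, these include the sets on which a given real coordinate equals a given element of $A\cup B$. This proves (†).

The final model satisfies BA and $2^{\aleph_0}=\aleph_2$, so $\mathfrak b=\aleph_2$ by Todorčević's theorem. To prove Theorem A, we must show that $\{T_\alpha:\alpha<\omega_1\}$ has no pseudointersection.

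## 4. Twin families

We use three elementary facts. Here $S,S'$ are uncountable subsets of $\omega_1$.

**Lemma 4.1.**

(a) Let $a_\alpha$ $(\alpha\in S)$ be finite sets and let $b_\beta$ $(\beta\in S')$ be pairwise disjoint finite sets. After passing to uncountable subsets of $S$ and $S'$, every $a_\alpha$ is disjoint from every $b_\beta$.

(b) Let $p_\beta$ $(\beta\in S)$ be conditions in a ccc poset. All but countably many of them force that $\{\beta\in S:p_\beta\in\dot G\}$ is uncountable.

(c) Let $0<|\Pi|\leq\aleph_1$, and let $f_\alpha:\Pi\to\mathrm{Ord}\cup\{\infty\}$ for $\alpha\in S$. There are $\pi\in\Pi$ and an uncountable $S_1\subseteq S$ such that, for each $\pi'\in\Pi$, we have $f_\alpha(\pi)\leq f_\alpha(\pi')$ for all but countably many $\alpha\in S_1$.

*Proof.* (a) Make the $a_\alpha$ a $\Delta$-system and discard the finitely many $b_\beta$ meeting its root. Now each set meets only finitely many sets of the other family. Choose indices alternately by recursion.

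(b) By the ccc, some $\delta<\omega_1$ is forced to bound this set whenever it is countable. Every $p_\beta$ with $\beta>\delta$ works.

(c) Enumerating $\Pi$ with repetitions, assume $\Pi=\omega_1$. Call $i$ a *record* for $\alpha$ if $f_\alpha(i)<f_\alpha(j)$ for all $j<i$. The set of records is finite and contains $0$. Choose $S_1$ so that these sets form a $\Delta$-system, and let $\pi$ be the largest element of the root. Given $\pi'$, for all but countably many $\alpha\in S_1$ the last record in $[0,\max(\pi,\pi')]$ is $\pi$. For these $\alpha$, the minimum of $f_\alpha$ on that interval is $f_\alpha(\pi)$. ∎

Fix $1\leq\xi<\omega_2$. Say that $p,q\in\mathbb P_\xi$ *match* if they have the same height, their rows agree on $F^p\cap F^q$, and
$$U^p(\zeta,\nu)\sim U^q(\zeta,\nu')\quad\text{whenever both are defined and }\nu\neq\nu'.$$

Matching conditions are compatible. To see this, take all rows and boxes of both, intersecting the two boxes when stage and index coincide. By induction on $\zeta$, the restriction of the result to $\zeta$ is a common extension of $p{\restriction}\zeta$ and $q{\restriction}\zeta$. The intersections at stage $\zeta$ are nonempty because this common extension forces $\dot x^\zeta_\nu$ into both boxes.

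A *family* is a sequence $\mathbf p=\langle p_\alpha:\alpha\in S\rangle$ in $\mathbb P_\xi$, where $S\subseteq\omega_1$ is uncountable and $\alpha\in F^{p_\alpha}$. We call $t^{p_\alpha}_\alpha$ the *marked row* of $p_\alpha$. Write $\mathbf q\leq\mathbf p$ if the index set of $\mathbf q$ is contained in $S$ and $q_\alpha\leq p_\alpha$ on it. To *thin out* a family is to pass to an uncountable subset of its index set.

**Definition.** Let $m\in\omega$. Families $\mathbf p,\mathbf p'$ are *$m$-twins* if, for all $\alpha,\beta$ in their respective index sets,
$$p_\alpha\text{ matches }p'_\beta\qquad\text{and}\qquad t^{p_\alpha}_\alpha\cap t^{p'_\beta}_\beta\subseteq m .$$
A *refinement* of $(\mathbf p,\mathbf p')$ is a pair of $m$-twins $(\mathbf q,\mathbf q')$, for the same $m$, with $\mathbf q\leq\mathbf p$ and $\mathbf q'\leq\mathbf p'$.

We usually suppress $m$, and we call the two families *left* and *right*.

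### Patterns

A family $\mathbf q'$ is *uniform* if:

- the height and the marked row are constant;
- the sets $F^{q'_\beta}$ form a $\Delta$-system, and the rows on its root are constant;
- the sets $\operatorname{dom}U^{q'_\beta}$ form a $\Delta$-system, and the boxes on its root $R$ are constant;
- the supports form a $\Delta$-system, and for each $\zeta$ in its root, the finite set $\mathcal U_\zeta=\{U^{q'_\beta}(\zeta,\nu):(\zeta,\nu)\notin R\}$ is constant.

Every family can be thinned out to a uniform one. The *pattern* of a uniform family is the finite list of these roots and constants. Since $\xi<\omega_2$, there are at most $\aleph_1$ patterns.

For $\alpha\in F^q$, say that $(q,\alpha)$ *fits* a pattern $\pi$ if:

- $q$ has the height listed in $\pi$, and its rows agree with the root rows of $\pi$ where both are defined;
- the intersection of $t^q_\alpha$ with the marked row of $\pi$ is contained in $m$;
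- each box $U^q(\zeta,\nu)$ is related to every root box of $\pi$ at stage $\zeta$ with index other than $\nu$, and to every member of $\mathcal U_\zeta$ if this is defined.

**Lemma 4.2.** Let $\mathbf q'$ be uniform with pattern $\pi$. If $\mathbf q,\mathbf q'$ are twins, then every $(q_\alpha,\alpha)$ fits $\pi$. Conversely, if every $(q_\alpha,\alpha)$ fits $\pi$, then $\mathbf q,\mathbf q'$ can be thinned out to twins.

*Proof.* Suppose that the three non-root parts of $q'_\beta$ are disjoint from $F^{q_\alpha}$, $\operatorname{dom}U^{q_\alpha}$ and the support of $q_\alpha$, respectively. Then the twin requirement for $\alpha,\beta$ says exactly that $(q_\alpha,\alpha)$ fits $\pi$. For a fixed $\alpha$, this disjointness holds for all but finitely many $\beta$. By Lemma 4.1(a), it holds for all pairs after thinning out. ∎

## 5. Extending twins into dense sets

The main step is the following.

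**Proposition 5.1.** For $1\leq\xi<\omega_2$ the following statement $\mathrm{Ext}(\xi)$ holds. Let $m\in\omega$, let $\mathbf p,\mathbf p'$ be $m$-twins in $\mathbb P_\xi$, and let $D_\alpha$ be open and dense below $p_\alpha$ for each $\alpha$. Then there is a refinement $(\mathbf q,\mathbf q')$ with $q_\alpha\in D_\alpha$ for all remaining $\alpha$.

By symmetry, $\mathrm{Ext}(\xi)$ also applies to the right family. It has two consequences that we use repeatedly.

*Deciding.* We may refine so that each condition on one side decides a name for a ground model object. The name may depend on the index. If the values lie in a fixed countable set, we may thin out to make the value constant.

*Transfer.* If all conditions on one side force the same sentence $\varphi$, we may refine so that both sides force it. Indeed, let the other side decide $\varphi$, and use the compatibility of matching conditions.

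The successor step of the proposition rests on the next lemma.

**Lemma 5.2 (Separation).** Assume $\mathrm{Ext}(\xi)$. Let $\mathbf p,\mathbf p'$ be twins in $\mathbb P_\xi$, and let $O\subseteq(\mathbb R^2)^k$ be a box, where $k\geq1$. Suppose that:

- each $p_\alpha$ forces that $\dot K_\alpha$ is a thin, relatively closed subset of $O$;
- each $p'_\beta$ forces $\dot z_\beta\in O$, where $\dot z_\beta=(\dot x^\xi_{\nu(\beta,i)})_{i<k}$ and the ordinals $\nu(\beta,i)$ are all distinct.

Then there are a refinement $(\mathbf q,\mathbf q')$ and a box $W\Subset O$ such that, for all $\alpha,\beta$,
$$q_\alpha\Vdash\overline W\cap\dot K_\alpha=\emptyset,\qquad q'_\beta\Vdash\dot z_\beta\in W.$$

*Proof.* Call a refinement $(\mathbf q,\mathbf q')$ *ranked*, with box $W\Subset O$ and ranks $\gamma_\alpha$, if
$$q_\alpha\Vdash\rho(\dot K_\alpha,W)=\gamma_\alpha,\qquad q'_\beta\Vdash\dot z_\beta\in W .$$
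Every refinement has a ranked refinement: decide a box on the right, then decide the ranks on the left. We need a ranked refinement with all ranks zero.

**Step 1: minimizing the ranks.** Let $\Pi$ be the set of pairs $(\pi,W)$ such that $W\Subset O$ and some uniform $\mathbf q'\leq\mathbf p'$ with pattern $\pi$ satisfies $q'_\beta\Vdash\dot z_\beta\in W$ for all $\beta$. Then $0<|\Pi|\leq\aleph_1$.

Let $f_\alpha(\pi,W)$ be the least $\gamma$ for which there is $q\leq p_\alpha$ such that $(q,\alpha)$ fits $\pi$ and $q\Vdash\rho(\dot K_\alpha,W)=\gamma$. If there is none, let it be $\infty$. Choose $(\pi,W)$ and $S_1$ by Lemma 4.1(c), and put $\gamma_\alpha=f_\alpha(\pi,W)$. Then:

> $(*)$ If a ranked refinement of $(\mathbf p{\restriction}S_1,\mathbf p')$ has ranks $\gamma'_\alpha$, then $\gamma_\alpha\leq\gamma'_\alpha$ for all but countably many of its indices $\alpha$.

To see this, let $W'$ be its box, and thin out its right family to a uniform one with pattern $\pi'$. Lemma 4.2 gives $f_\alpha(\pi',W')\leq\gamma'_\alpha$, and $(*)$ follows from the choice of $(\pi,W)$.

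Such ranked refinements exist, so $\gamma_\alpha\neq\infty$ for uncountably many $\alpha\in S_1$. For these $\alpha$ choose $q_\alpha$ witnessing the value $\gamma_\alpha$. Choose $\mathbf q'$ witnessing $(\pi,W)\in\Pi$. By Lemma 4.2 we can thin out to a ranked refinement $(\mathbf q,\mathbf q')$ with box $W$ and ranks $\gamma_\alpha$.

If uncountably many $\gamma_\alpha$ are zero, we are done. So assume that all are positive. We will contradict $(*)$.

Refine so that every $q_\alpha$ forces one fixed rational $\delta$ to satisfy Lemma 2.1 for $\dot K_\alpha$ and $W$. Refine again so that every $q'_\beta$ forces $\dot z_\beta$ into one fixed box $W^*\subseteq W$ of diameter less than $\delta$. We keep the notation $(\mathbf q,\mathbf q')$. Let $n$ be the common height.

**Step 2: moving the mark.** By Lemma 4.1(a), we may thin out so that some uncountable $J\subseteq\omega_1$ is disjoint from all $F^{q_\alpha}$ and all $F^{q'_\beta}$. For $\varepsilon\in J$ and $\beta>\varepsilon$, let $q'_\beta+\varepsilon$ be $q'_\beta$ with an empty row added at $\varepsilon$. Put
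$$\dot I_\varepsilon=\{\beta>\varepsilon:q'_\beta+\varepsilon\in\dot G\}.$$
By Lemma 4.1(b), some condition $s_\varepsilon$ of the form $q'_\beta+\varepsilon$ forces that $\dot I_\varepsilon$ is uncountable. The families $\mathbf q$ and $\mathbf s=\langle s_\varepsilon:\varepsilon\in J\rangle$ are twins, since matching is unaffected and the new marked rows are empty.

By (A1), $s_\varepsilon$ forces that there are $\beta_0,\beta_1\in\dot I_\varepsilon$ with $\dot z_{\beta_0}\sim\dot z_{\beta_1}$. Both tuples lie in $W^*$. By $\mathrm{Ext}(\xi)$, we obtain a refinement $(\mathbf r,\mathbf s^*)$ of $(\mathbf q,\mathbf s)$, ordinals $\beta_0(\varepsilon),\beta_1(\varepsilon)>\varepsilon$, and fixed boxes $W^0,W^1\subseteq W^*$ with $\overline{W^0}\sim\overline{W^1}$, such that
$$s^*_\varepsilon\leq q'_{\beta_i(\varepsilon)}+\varepsilon,\qquad s^*_\varepsilon\Vdash\dot z_{\beta_i(\varepsilon)}\in W^i\qquad(i=0,1).$$
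By the choice of $\delta$, we may refine further so that, for one fixed $i<2$ and some ordinals $\gamma'_\alpha<\gamma_\alpha$,
$$r_\alpha\Vdash\rho(\dot K_\alpha,W^i)=\gamma'_\alpha .$$

**Step 3: moving the mark back.** Since $\beta_i(\varepsilon)>\varepsilon$, we can thin out to make $\beta_i$ injective. Define $r'_{\beta_i(\varepsilon)}=s^*_\varepsilon$. Then $\mathbf r'\leq\mathbf q'$, and every $r_\alpha$ matches every $r'_\beta$.

We check the marked rows. Let $\beta=\beta_i(\varepsilon)$ and $j\in t^{r_\alpha}_\alpha\cap t^{s^*_\varepsilon}_\beta$.

- If $j<n$, then $j\in t^{q_\alpha}_\alpha\cap t^{q'_\beta}_\beta$, so $j<m$.
- If $j\geq n$, then $j\in t^{s^*_\varepsilon}_\varepsilon$, because $s^*_\varepsilon\leq q'_\beta+\varepsilon$ and $\varepsilon<\beta$. As $\mathbf r,\mathbf s^*$ are twins, again $j<m$.

Thus $(\mathbf r,\mathbf r')$ is a ranked refinement of $(\mathbf p{\restriction}S_1,\mathbf p')$ with box $W^i$ and ranks $\gamma'_\alpha<\gamma_\alpha$. This contradicts $(*)$. ∎

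### Proof of Proposition 5.1

We induct on the length of the iteration.

**The case $\xi=1$.** Thin out so that the sets $F^{p'_\beta}$ form a $\Delta$-system with root $F$ and the rows on $F$ are constant. We may also assume that $\beta\notin F$ and that every non-root element lies above all elements of $F$.

Add the rows on $F$ to each $p_\alpha$. This is consistent by matching. Extend the result to $q_\alpha\in D_\alpha$, and thin out so that the height $n^*$ of $q_\alpha$ and its rows on $F$ are constant.

Let $q'_\beta$ have height $n^*$ and $F^{q'_\beta}=F^{p'_\beta}$. Copy its rows on $F$ from the $q_\alpha$, and add no new elements to its other rows. Then $q'_\beta\leq p'_\beta$. Indeed, clause 2 of the order is trivial when the larger ordinal is outside $F$. Otherwise both ordinals are in $F$, and the clause is inherited from $q_\alpha$.

By Lemma 4.1(a), thin out so that $F^{q'_\beta}\cap F^{q_\alpha}=F$ for all $\alpha,\beta$. The conditions now match. The right marked rows have not changed, so the two families are twins.

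**Limit $\lambda$.** Thin out so that the supports of the $p'_\beta$ form a $\Delta$-system, and take $1\leq\xi<\lambda$ above its root. The set
$$\{q{\restriction}\xi:q\in D_\alpha,\ q\leq p_\alpha\}$$
is open and dense below $p_\alpha{\restriction}\xi$. By $\mathrm{Ext}(\xi)$, the restricted families have a refinement $(\mathbf r,\mathbf r')$ with $r_\alpha=q_\alpha{\restriction}\xi$ for some $q_\alpha\leq p_\alpha$ in $D_\alpha$.

Put $q'_\beta={r'_\beta}^\frown p'_\beta$. The supports of the $q'_\beta$ are pairwise disjoint on $[\xi,\lambda)$. By Lemma 4.1(a), thin out so that on this interval they are also disjoint from the supports of all the $q_\alpha$. Then $(\mathbf q,\mathbf q')$ is the required refinement.

**From $\xi$ to $\xi+1$.** In this step, the boxes and indices of a condition are those at stage $\xi$, and we write $\dot x_\nu$ for $\dot x^\xi_\nu$. If we refine the restrictions to $\mathbb P_\xi$ and reattach stage $\xi$, we get a refinement in $\mathbb P_{\xi+1}$.

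*Preparation.* Thin out so that the index sets of the $p'_\beta$ form a $\Delta$-system with root $R$ and non-root parts $\{\nu(\beta,i):i<k\}$. Arrange that their boxes are constant, say $V_\nu$ for $\nu\in R$ and $O_i$ for $\nu(\beta,i)$.

By transfer, assume that $p_\alpha{\restriction}\xi\Vdash\dot x_\nu\in V_\nu$ for all $\nu\in R$. Add these boxes to $p_\alpha$, intersecting with the old box if the index is already present. By matching, the result is a condition, which we again call $p_\alpha$.

Every box of $p_\alpha$ is related to every $O_i$. For the old boxes, use matching with a $\beta$ whose non-root indices do not occur in $p_\alpha$. For the new ones, use $V_\nu\sim O_i$.

*The obstruction is thin.* Suppose that $k\geq1$, and let $O=\prod_{i<k}O_i$. Work in $V[G_\xi]$, where $p_\alpha{\restriction}\xi\in G_\xi$. Call a box $W\subseteq O$ *safe* for $\alpha$ if there is $q\in D_\alpha$ such that $q\leq p_\alpha$, $q{\restriction}\xi\in G_\xi$, and every box of $q$ is related to every factor of $W$. Let $K_\alpha$ be $O$ minus the union of the safe boxes. It is relatively closed in $O$. We claim that it is thin.

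Suppose that $P\subseteq K_\alpha$ is thick. By (A2), some $z\in X_\xi^k\cap O$ is a limit of elements $y\in P$ with $y\sim z$. The set $c(p_\alpha)\cup\{z_i:i<k\}$ is a chain in $X_\xi$. By density, it is contained in $c(q)$ for some $q\leq p_\alpha$ in $D_\alpha$ with $q{\restriction}\xi\in G_\xi$.

Take $y\in P$ related to $z$ and sufficiently close to it. Then each $y_i$ is related to every point of $c(q)$: to $z_i$ by choice, and to the other points by openness. Shrink the boxes of $q$, strengthening $q{\restriction}\xi$ within $G_\xi$. The resulting condition witnesses that a small box around $y$ is safe. This contradicts $y\in K_\alpha$ and proves the claim.

*Meeting the dense sets.* Back in $V$, apply Lemma 5.2 to the restricted families, the names $\dot K_\alpha$, and $\dot z_\beta=(\dot x_{\nu(\beta,i)})_{i<k}$. We obtain a refinement $(\mathbf r,\mathbf r')$ in $\mathbb P_\xi$ and a box $W\Subset O$ such that $r'_\beta\Vdash\dot z_\beta\in W$, and $r_\alpha$ forces that safe boxes cover $\overline W$.

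By compactness, finitely many suffice. Decide them and their witnesses on the left, and thin out to make the finite cover constant. Then decide on the right which member of the cover contains $\dot z_\beta$, and make this constant too. We now have a fixed box $W'\subseteq O$ and conditions $u_\alpha\leq p_\alpha$ in $D_\alpha$ such that:

- $r_\alpha\leq u_\alpha{\restriction}\xi$;
- every box of $u_\alpha$ is related to every factor $W'_i$;
- $r'_\beta\Vdash\dot z_\beta\in W'$.

If $k=0$, only the first of these is needed, and $\mathrm{Ext}(\xi)$ gives it directly.

Thin out so that the boxes $V'_\nu=U^{u_\alpha}(\xi,\nu)\subseteq V_\nu$, for $\nu\in R$, are constant. By transfer, refine so that every $r'_\beta$ forces $\dot x_\nu\in V'_\nu$ for $\nu\in R$.

Put $q_\alpha={r_\alpha}^\frown u_\alpha\in D_\alpha$. Let $q'_\beta$ be $r'_\beta$ with the box $V'_\nu$ at each $\nu\in R$ and the box $W'_i$ at $\nu(\beta,i)$. This is a condition below $p'_\beta$.

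These conditions match at stage $\xi$. The boxes $V'_\nu$ are also boxes of $q_\alpha$, with the same indices, and the boxes $W'_i$ are related to all boxes of $q_\alpha$. The remaining requirements hold because $\mathbf r,\mathbf r'$ are twins. ∎

## 6. Proof of Theorem A

Every real of the final model appears at a stage $\xi<\omega_2$. So suppose, for a contradiction, that $p\in\mathbb P_\xi$ forces $\dot Y$ to be a pseudointersection of the $\dot T_\alpha$.

Choose a family $\mathbf p=\langle p_\alpha:\alpha\in S\rangle$ of extensions of $p$, of constant height $n$, and a fixed $l\in\omega$ such that
$$p_\alpha\Vdash\dot Y\setminus l\subseteq\dot T_\alpha .$$

We first find twins that both lie below $\mathbf p$. By Lemma 4.1(a), assume that an uncountable $J\subseteq\omega_1$ is disjoint from all $F^{p_\alpha}$. By Lemma 4.1(b), assume that every $p_\alpha$ forces that $\{\beta\in S:p_\beta\in\dot G\}$ is uncountable.

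For $\varepsilon\in J$, let $s_\varepsilon$ have height $n$, a single empty row at $\varepsilon$, and no boxes. Then $\mathbf p,\mathbf s$ are $0$-twins. By transfer, refine so that the right family also forces that uncountably many $p_\beta$ lie in $\dot G$. Refine again to $(\mathbf q,\mathbf s^*)$ with $s^*_\varepsilon\leq p_{\beta(\varepsilon)}$ for some $\beta(\varepsilon)>\varepsilon$. Thin out to make $\beta(\cdot)$ injective, and put $q'_{\beta(\varepsilon)}=s^*_\varepsilon$.

Now $\mathbf q,\mathbf q'\leq\mathbf p$, and every $q_\alpha$ matches every $q'_\beta$. Choose $m$ at least as large as $l$ and their common height. Then $\mathbf q,\mathbf q'$ are $m$-twins.

Since $\dot Y$ is forced to be infinite, Proposition 5.1 gives $m$-twins $(\mathbf r,\mathbf r')$ refining them, and a fixed $j\geq m$, such that every $r_\alpha$ forces $j\in\dot Y$ and has height greater than $j$.

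Take any $r_\alpha$ and $r'_\beta$. They have a common extension, which forces $j\in\dot T_\alpha\cap\dot T_\beta$. Both have height greater than $j$, so
$$j\in t^{r_\alpha}_\alpha\cap t^{r'_\beta}_\beta\subseteq m .$$
This contradicts $j\geq m$. Hence the tower has no pseudointersection, and $\mathfrak p=\aleph_1$. ∎

## 7. Proof of Theorem B

Every nonempty perfect Polish space $Z$ contains a dense copy of $\omega^\omega$. So $\mathrm{BA}(Z)$ implies $\mathrm{BA}^-$, and in particular BA does. We now assume $\mathrm{BA}^-$ and prove $\mathrm{BA}(Z)$ for the spaces in the theorem.

### Two known consequences of $\mathrm{BA}^-$

These appear in [13], where the second is credited to Medini. We include the short proofs. Call a nonempty separable metrizable space *$\aleph_1$-crowded* if all its nonempty open sets have size $\aleph_1$.

*All $\aleph_1$-crowded spaces are homeomorphic.* First, CH fails. Otherwise $\omega^\omega$ and a suitable $\sigma$-compact subset would both be $\aleph_1$-dense, although they are not homeomorphic. So an $\aleph_1$-crowded space is zero-dimensional and embeds densely in $2^\omega$. Its image misses a countable dense set, so it embeds densely in $\omega^\omega$. Now apply $\mathrm{BA}^-$.

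*We have $\mathfrak b>\aleph_1$.* By a theorem of Lusin (see [11]), there is a set of reals of size $\aleph_1$ in which every countable subset is relatively $G_\delta$. It has an $\aleph_1$-crowded subspace. Hence every $\aleph_1$-dense set of reals has this property, and so does every set of reals of size $\aleph_1$. If $Y$ is a set of $\aleph_1$ irrationals, then $\mathbb Q$ is relatively $G_\delta$ in $Y\cup\mathbb Q$. So $Y$ lies in a $\sigma$-compact set of irrationals, as required.

Nonempty Polish spaces are continuous images of $\omega^\omega$. Therefore:

> $(**)$ Every subset of size at most $\aleph_1$ of a Polish space is covered by countably many compact subsets of that space.

### Tame compact sets

Let $Z$ be $2^\omega$ or a manifold of dimension $n\geq2$. Use a metric $d$ inherited from the one-point compactification if $Z$ is not compact. Autohomeomorphisms of $Z$ are then uniformly continuous, and they form a complete space under
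$$\hat d(g,h)=\sup_x d(g(x),h(x))+\sup_x d(g^{-1}(x),h^{-1}(x)).$$

A *cell* is a nonempty clopen set if $Z=2^\omega$, and an open set homeomorphic to $\mathbb R^n$ otherwise. A compact nowhere dense set is *tame* if, for every $\epsilon>0$, it is covered by finitely many disjoint cells of diameter less than $\epsilon$. Tame sets are zero-dimensional. Tameness passes to closed subsets and is preserved by autohomeomorphisms.

Every $A\subseteq Z$ of size $\aleph_1$ is covered by countably many tame sets. In $2^\omega$, apply $(**)$ in the complement of a countable dense set missing $A$. In a manifold, work in each of countably many charts $\mathbb R^n$. Choose a countable dense $Q\subseteq\mathbb R$ missing all coordinates of points of $A$, and apply $(**)$ in $(\mathbb R\setminus Q)^n$. Compact subsets of this space are tame, as one sees from grids with endpoints in $Q$.

The next lemma is classical. We include a proof for our definition of tameness.

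**Lemma 7.1.** A homeomorphism $e:C\to C'$ between tame subsets of a cell $U$ extends to an autohomeomorphism of $Z$ that is the identity outside $U$.

*Proof.* For $2^\omega$, this is the Knaster–Reichbach theorem [8]: homeomorphisms between closed nowhere dense subsets of the Cantor set extend to autohomeomorphisms.

Let $Z$ be a manifold. An *approximation* to $e$ is a pair $(g,\mathcal V)$, where $g$ is an autohomeomorphism, $\mathcal V$ is a finite cover of $C$ by disjoint cells, and $e(C\cap V)\subseteq g(V)$ for $V\in\mathcal V$. Then $(g^{-1},g\mathcal V)$ is an approximation to $e^{-1}$. We start with $(\mathrm{id},\{U\})$.

Given $(g,\mathcal V)$, choose a finite cover $\mathcal V^*$ of $C$ by disjoint cells that refines $\mathcal V$ and has mesh as small as desired. We find an approximation $(g^*,\mathcal V^*)$ with $g^*=g$ outside $\bigcup\mathcal V$ and $g^*(V)=g(V)$ for $V\in\mathcal V$.

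The tame set $g^{-1}(C')$ is partitioned into the compact pieces $g^{-1}e(C\cap V^*)$, for $V^*\in\mathcal V^*$. Cover it by finitely many small disjoint cells $N_j$. We arrange that $N_j$ meets only the piece belonging to one cell $V^*_j$, and lies in the same member of $\mathcal V$ as $V^*_j$.

Since $n\geq2$, compactly supported homeomorphisms of $\mathbb R^n$ act transitively on injective tuples of each finite length. So there is an autohomeomorphism $u$, supported in $\bigcup\mathcal V$ and preserving each of its cells, such that $u(N_j)$ meets $V^*_j$ for every $j$. Next, choose $w$ supported in $\bigcup_j N_j$ that compresses the compact set $g^{-1}(C')\cap N_j$ into $N_j\cap u^{-1}(V^*_j)$ for every $j$. Then $g^*=g\circ(uw)^{-1}$ works.

Apply this step alternately to $e$ and $e^{-1}$. We get approximations $(g_i,\mathcal V_i)$ such that the meshes of both $\mathcal V_i$ and $g_i\mathcal V_i$ tend to zero. For $j\geq i$, the distance $\hat d(g_i,g_j)$ is at most the sum of these two meshes. So the $g_i$ converge to an autohomeomorphism. It extends $e$ and is the identity outside $U$. ∎

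### The back-and-forth construction

Let $A,B\subseteq Z$ be $\aleph_1$-dense. Call a tame set $C$ *portable from $A$ to $B$* if for every nonempty open $V$ there is an embedding $e:C\to V$ with tame image and $e^{-1}(B)=A\cap C$. Closed subsets of portable sets are portable.

**Lemma 7.2.** The set $A$ is covered by countably many sets portable from $A$ to $B$.

*Proof.* For each $V$ in a countable base, some tame subset of $V$ meets $B$ in an uncountable set. Let $P_V$ be the set of condensation points of this intersection. Then $P_V\subseteq V$ is tame and $B\cap P_V$ is $\aleph_1$-crowded.

So $A$ is homeomorphic to $B\cap P_V$. By Lavrentiev's theorem [7, Theorem 3.9], this homeomorphism extends to an embedding $e_V:Y_V\to P_V$, where $Y_V\supseteq A$ is a $G_\delta$ set. By injectivity, $e_V^{-1}(B)=A$.

By $(**)$, cover $A$ by countably many compact subsets of $\bigcap_V Y_V$. Intersect them with the members of a countable tame cover of $A$. The resulting sets are portable. ∎

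We finish with an argument modelled on the uniqueness of absorbing sets [4]. Call $(h,L)$ *correct* if $h$ is an autohomeomorphism, $L$ is compact, and $x\in A\Leftrightarrow h(x)\in B$ for all $x\in L$.

**Lemma 7.3.** Let $(h,L)$ be correct and let $C$ be portable from $A$ to $B$. Then there is $h^*$, arbitrarily close to $h$ and equal to it on $L$, such that $(h^*,L\cup C)$ is correct.

*Proof.* Partition $C\setminus L$ into countably many nonempty clopen subsets $C_i$ of $C$. Let $\delta_i>0$ be at most the distance from $C_i$ to the compact set $(C\cup L)\setminus C_i$. The open $\delta_i/3$-neighbourhoods of the $C_i$ are pairwise disjoint and miss $L$.

Fix $\epsilon>0$. Inside the $i$-th neighbourhood, cover $C_i$ by finitely many disjoint cells of diameter less than $\epsilon/(i+1)$. For each such cell $U$, the set $C\cap U$ is compact and portable. Choose an embedding $e_U:C\cap U\to h(U)$ as in the definition of portability. By Lemma 7.1, extend $h^{-1}e_U$ to an autohomeomorphism $g_U$ that is the identity outside $U$.

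The cells are disjoint, and only finitely many have diameter above any given positive bound. So the $g_U$ combine to an autohomeomorphism $g$ that fixes $L$ pointwise and moves points by less than $\epsilon$. Take $h^*=hg$, with $\epsilon$ sufficiently small. ∎

Cover $A$ and $B$ as in Lemma 7.2, in the two directions. Starting from $(\mathrm{id},\emptyset)$, apply Lemma 7.3 alternately to the homeomorphism and its inverse. We get correct pairs $(h_i,L_i)$ such that
$$L_i\subseteq L_{i+1},\qquad h_{i+1}{\restriction}L_i=h_i{\restriction}L_i,\qquad \hat d(h_i,h_{i+1})<2^{-i},$$
and such that $A\subseteq\bigcup_i L_i$ and $B\subseteq\bigcup_i h_i(L_i)$. The limit $h$ is an autohomeomorphism with $h(A)=B$.

Finally, identify $\omega^\omega$ with $2^\omega\setminus Q$, where $Q$ is countable and dense. Run the construction in $2^\omega$, choosing the portable sets and the sets $P_V$ inside $2^\omega\setminus Q$. Add the singletons from $Q$ to both lists, and always send them to points of $Q$. This maintains $x\in Q\Leftrightarrow h_i(x)\in Q$ on $L_i$. The limit satisfies $h(Q)=Q$, so it restricts to the required autohomeomorphism of $\omega^\omega$. ∎

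## 8. Proof of Theorem C

We use Kunen's construction of a set whose square is covered by countably many smooth curves [9, Section 2]. It gives, in ZFC, a Cantor set $H\subseteq\mathbb R$, distinct points $e_\alpha\in H$ $(\alpha<\omega_1)$, and countably many maps $\varphi_i:H\to H$ with two properties.

1. If $\alpha<\beta$, then $e_\alpha=\varphi_i(e_\beta)$ for some $i$.
2. For all $i$ and $j\geq1$, there is $M_{i,j}$ such that $|\varphi_i(u)-\varphi_i(v)|\leq M_{i,j}|u-v|^j$ on $H$.

Put
$$D=\{e_\alpha:\alpha<\omega_1\}+\mathbb Q,\qquad E=\{e_{\alpha+1}:\alpha<\omega_1\}+\mathbb Q .$$
Both sets are $\aleph_1$-dense. Let $f:D\to E$ be injective. For each limit $\alpha$, write $f(e_\alpha)=e_{\beta(\alpha)}+q_\alpha$, where $\beta(\alpha)$ is a successor and $q_\alpha\in\mathbb Q$.

The map $\beta(\cdot)$ is countable-to-one, and $\beta(\alpha)\neq\alpha$. By the pressing-down lemma, $\beta(\alpha)>\alpha$ for uncountably many $\alpha$. Hence there are $i\in\omega$, $q\in\mathbb Q$ and an uncountable $S\subseteq D$ with $x=\varphi_i(f(x)-q)$ for all $x\in S$. Thus
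$$|x-d|\leq M_{i,j}\,|f(x)-f(d)|^j\qquad(x,d\in S,\ j\geq1).$$
Given $\theta>0$, take $j>1/\theta$. The conclusion of Theorem C follows at every non-isolated point $d$ of $S$. ∎

In particular, $f$ is neither Lipschitz nor differentiable on $D$. So one cannot require $D^*=D$ in [9, Theorem 1.6], under PFA or any other consistent hypothesis.

## References

1. U. Avraham and S. Shelah, *Martin's axiom does not imply that every two $\aleph_1$-dense sets of reals are isomorphic*, Israel J. Math. 38 (1981), 161–176.
2. S. Baldwin and R. E. Beaudoin, *Countable dense homogeneous spaces under Martin's axiom*, Israel J. Math. 65 (1989), 153–164.
3. J. E. Baumgartner, *All $\aleph_1$-dense sets of reals can be isomorphic*, Fund. Math. 79 (1973), 101–106.
4. C. Bessaga and A. Pełczyński, *Selected Topics in Infinite-Dimensional Topology*, PWN, 1975.
5. S. H. Hechler, *Short complete nested sequences in $\beta N\setminus N$ and small maximal almost-disjoint families*, General Topology Appl. 2 (1972), 139–149.
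6. J. Ihoda (H. Judah) and S. Shelah, *Souslin forcing*, J. Symbolic Logic 53 (1988), 1188–1207.
7. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
8. B. Knaster and M. Reichbach, *Notion d'homogénéité et prolongements des homéomorphies*, Fund. Math. 40 (1953), 180–193.
9. K. Kunen, *Forcing and differentiable functions*, arXiv:0912.3733.
10. K. Kunen, *Homeomorphisms with small twist*, arXiv:1202.5813.
11. A. W. Miller, *Special subsets of the real line*, in Handbook of Set-Theoretic Topology, North-Holland, 1984, 201–233.
12. J. Steprāns and W. S. Watson, *Homeomorphisms of manifolds with prescribed behaviour on large dense sets*, Bull. London Math. Soc. 19 (1987), 305–310.
13. C. B. Switzer, *Weak Baumgartner axioms and universal spaces*, arXiv:2502.10029.
14. C. B. Switzer, *A note on adding isomorphisms and the pseudointersection number*, arXiv:2510.11155.
15. S. Todorčević, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
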